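\documentclass{llncs}

\usepackage{amsmath,amssymb}
\usepackage{paralist}

\newcommand{\Reg}{\mathcal{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\close}{\mathsf{close}}
\newcommand{\commit}{\mathsf{commit}}
\newcommand{\decide}{\mathsf{decide}}
\newcommand{\won}{\mathsf{won}}
\newcommand{\shown}{\mathit{shown}}
\newcommand{\head}[1]{\smallskip\noindent{\it #1}}

\title{Space Lower Bounds for Set Agreement in\\ Asynchronous Shared-Memory Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}

\maketitle

\begin{abstract}
We study how much agreement $n$ asynchronous processes can reach through a
small number of read/write registers. In $k$-set agreement, the processes
must decide on at most $k$ of their inputs. For obstruction-free or randomized
protocols, $n-k+1$ registers are known to suffice and $\lceil n/k\rceil$ to be
necessary. For $k=n/2$ this leaves every possibility between $2$ and $n/2+1$.

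We prove that $\Omega(n^{2/3})$ registers are necessary whenever
$k\leq(1-\epsilon)n$ for a fixed $\epsilon>0$, and that more than
$\sqrt{n-k}-\frac12$ are necessary for every $k<n$. In particular, a bounded
number of registers suffices if and only if $n-k$ is bounded. The bounds hold
for processes with identities and for registers of unbounded size. The proof
turns any protocol with $m$ registers into a deterministic algorithm that
terminates as long as more than $m(m+1)$ processes survive.
\end{abstract}

\section{Introduction}

We investigate the limits of coordination in \emph{asynchronous shared-memory
systems with few registers}. In such a system, $n$ processes run at arbitrary
speeds, may crash, and communicate by reading and writing $m$ registers. No
process can make a read and a write in one atomic step. Esparza, Ganty, and
Majumdar~\cite{EGM13} showed that safety of such systems can be verified at low
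cost when the memory is bounded and the number of anonymous processes is not.
They took this as evidence that such systems are too weak to implement
primitives like consensus, a question left by Guerraoui and
Ruppert~\cite{GR07}. We ask how weak they are. How much agreement can be had
from $m$ registers, even if processes have identities and registers are
unbounded?

The standard measure of agreement is \emph{$k$-set agreement}~\cite{Cha93}.
Every process has an input, every decided value must be an input, and at most
$k$ distinct values may be decided. We only require \emph{solo termination}: a
process that runs alone must be able to decide. This covers obstruction-free
and randomized wait-free protocols. The task can be solved with $n-k+1$
registers~\cite{BRS18}. Ellen, Gelashvili, and Zhu~\cite{EGZ18} proved that
$\lceil n/k\rceil$ registers are necessary, and conjectured that $n-k+1$ are.
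To our knowledge theirs is the best lower bound to date. It is constant
when $k$ is proportional to $n$, and does not exclude that two registers solve
$(n/2)$-set agreement for all $n$.

We prove that every solo-terminating protocol for $k$-set agreement among $n>k$
processes with $m$ registers satisfies
\[
 m\;\geq\;\Bigl(\frac{(n-k)^2}{12\,n}\Bigr)^{2/3}
 \qquad\text{and}\qquad
 m(m+1)\;\geq\; n-k\enspace .
\]
The first bound is $\Omega(n^{2/3})$ throughout the range $k\leq(1-\epsilon)n$.
The second shows that the space complexity is polynomially related to $n-k$
for all $n$ and $k$. It has a strong consequence for parameterized systems. If
the number of registers is fixed, then in some execution all but a constant
number of processes decide pairwise different values. We do not obtain the
conjectured value $n-k+1$, which remains open.

Both bounds come from a simulation. Suppose that some processes are about to
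write to all the registers of a set $F$. Just before this \emph{block write}
we can insert a solo run of another process, provided that it writes only
inside $F$, and nobody will notice. The run ends either in a decision or with a
pending write outside $F$. Our $n$ simulators assemble such block writes
together. They publish their pending writes, so that anybody can execute
them, and a crash costs little more than the process that crashed. If $m$ is
too small, the simulators solve $k$-set agreement deterministically despite $k$
crashes, which is impossible.

The difficulty is that the simulators cannot reach consensus, not even on
which writes form a block. We organize their work around conditions that stay
true once they become true. For the exponent $2/3$, a simulator also keeps
several alternative pasts for its process, each leading to a write to a
different register, and lets the others choose among them. The choices are
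consistent because a chain of sets has at most one member of each size.

\head{Related Works.}
Block writes go back to Burns and Lynch~\cite{BL93}. For consensus, Fich,
Herlihy, and Shavit~\cite{FHS98} proved an $\Omega(\sqrt n)$ space bound.
Gelashvili~\cite{Gel15} proved $\Omega(n)$ for anonymous processes,
Zhu~\cite{Zhu16} proved $n-1$ in general, and the exact value $n$ is
from~\cite{EGZ18}. Delporte-Gallet et al.~\cite{DFKR15} proved that $n-k+1$
registers are needed for \emph{repeated} set agreement, where an unbounded
sequence of instances must be solved in the same memory. Ovens~\cite{Ove23}
proved that $\lceil n/k\rceil-1$ swap objects are needed for one instance. Not
every hard task needs much space: test-and-set can be solved with $O(\log n)$
registers~\cite{GHHW15}.

The closest work is~\cite{EGZ18}. We take from it the plan of reducing to the
impossibility of set agreement, the idea of revising the past of a simulated
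process, and the use of timestamps to simulate block writes. In~\cite{EGZ18} a
simulator builds its block writes alone, from $m$ processes of its own. A crash
then removes $m$ processes, and this is the source of the quotient $n/k$. Our
nested covers resemble the staircases of covering processes
in~\cite{FHS98,HHPW14}. Our locks adapt the one-bit mutual exclusion algorithm
of~\cite{BL93}, and we charge each blocked lock to a crash as in the BG
simulation~\cite{BGLR01}.

\section{Formal Model: Protocols and Simulations}
\label{sec:model}

\noindent{\it Protocols.}
Fix processes $1,\ldots,n$, a set $\Reg$ of $m\geq1$ registers, and a possibly
infinite set $\G$ of values. A \emph{memory} is a map $\mu\colon\Reg\to\G$. A
\emph{protocol} $\Pi$ consists of an initial memory and, for every process and
every input, a labeled transition system. These systems need not be finite or
deterministic. They have four kinds of actions:
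\begin{compactitem}
\item a read $r(\mu)$, enabled when the memory is $\mu$;
\item a write $w(R,v)$, always enabled, which stores $v$ in register $R$;
\item internal actions, which model local computation and coin flips;
\item a decision $\mathit{dec}(v)$, after which the process has no transitions.
\end{compactitem}
Thus a process may read all registers at once, which only strengthens a lower
bound. A \emph{configuration} consists of a memory and a state of every
process. An \emph{execution} is a finite sequence of enabled transitions from
the initial configuration for some inputs. A \emph{solo run} of $p$ is a finite
sequence of enabled transitions of $p$ alone. Whether it can be executed
depends only on the state of $p$ and the memory.

\begin{definition}
A protocol is \emph{solo-terminating} if, from every reachable configuration,
every undecided process has a solo run that ends in a decision. It
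\emph{solves $k$-set agreement} if, for all inputs from $\{0,\ldots,k\}$ and in
every execution, each decided value is an input and at most $k$ distinct values
are decided.
\end{definition}

\head{Boards.}
The simulation is run by $n$ deterministic \emph{simulators}, also named
$1,\ldots,n$. They share a \emph{board}, which is an initially empty set of
records. A simulator can atomically \emph{post} a record, or \emph{look} at the
whole board. A board is a single-writer snapshot object in which every
simulator stores its own records. It therefore has a wait-free implementation
from read/write registers~\cite{AADGMS93}.

We reserve the word \emph{execution} for $\Pi$ and speak of \emph{runs} of the
simulators. The contents of the board at any moment of a run is also called a
board. Records are never removed, so the boards of a run form a chain under
inclusion. A simulator is \emph{correct} if it does not crash, and a correct
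simulator keeps taking steps until it stops by itself.

\begin{definition}
An \emph{$f$-resilient simulation} of $\Pi$ is an algorithm for the simulators,
where simulator $p$ receives an input for process $p$, such that:
\begin{compactenum}
\item for every finite run there is an execution of $\Pi$, with the same
inputs, in which all the values decided in the run are decided; and
\item if at most $f$ simulators crash, then every correct simulator decides.
\end{compactenum}
\end{definition}

Besides snapshots, we use one known result.

\begin{theorem}[\cite{BG93,BGLR01,HS99,SZ00}]\label{thm:impossible}
Let $n>k\geq1$. No deterministic algorithm for $n$ processes communicating
through read/write registers, of any number and size, solves $k$-set agreement
so that all correct processes decide whenever at most $k$ crash.
\end{theorem}

Hence a protocol that solves $k$-set agreement has no $k$-resilient simulation.

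\section{Simulation, Soundness, and Progress}
\label{sec:simulation}

Fix a solo-terminating protocol $\Pi$ and integers $c,t\geq1$. We describe a
simulation and establish two properties of it, the Soundness and Progress
Lemmas. The first says that the work of the simulators can always be arranged
into one execution of $\Pi$. The second says that some simulator decides if
enough of them survive.

\subsection{Simulation}

The simulators work in \emph{phases}. A phase collects pending writes, $c+1$
for each register, arranged in layers $0,\ldots,c$. Each of the layers
$1,\ldots,c$ can prepare the memory for one hidden solo run. Layer $0$ then
erases the traces of these runs. While a phase waits for participants, a nested
phase produces them.

\head{Options.}
Simulator $p$ keeps a \emph{base state} $\sigma$ of process $p$, at first the
initial state, and a table of options, at first empty. An \emph{option} for a
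register $R$ is a solo run of $p$ from $\sigma$ and some memory, followed by a
transition $w(R,v)$. The table has at most one option per register, and $O$
denotes the set of registers that have one. The options are alternatives, and
at most one of them will take place. To \emph{adopt} an option is to replace
$\sigma$ by the state after its final write and to empty the table.

\head{Frames and phases.}
A \emph{frame} $\alpha$ is a finite sequence of pairs of integers. It will be
given a \emph{rank} $g\in\{0,\ldots,m\}$ and a \emph{scope} $U\subseteq\Reg$. A
\emph{phase} is a pair $\varphi=(\alpha,i)$, where $i\geq0$ is its
\emph{round}, and has the rank and scope of $\alpha$. It has two kinds of
\emph{places} at which records can be posted.
\begin{compactitem}
\item There are $t$ \emph{seats}, numbered $0,\ldots,t-1$. A record at a seat
is a \emph{request}. It lists the register and value of the final write of
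every option of its owner.
\item There is a \emph{cell} $(R,\ell)$ for every $R\in U$ and every
\emph{layer} $\ell\in\{0,\ldots,c\}$. A record at this cell is an \emph{offer}.
It contains the value of its owner's option for $R$.
\end{compactitem}
Requests and offers carry a \emph{tag} $(p,e)$, where $p$ is the owner and $e$
is a serial number. Tags are ordered lexicographically.

Let $S$ be a board. A place is \emph{occupied} in $S$ if $S$ has a record at
it, and \emph{vacant} otherwise. The \emph{holder} of an occupied place is its
record with the greatest tag. A register of $U$ is \emph{full} if all its $c+1$
cells are occupied, and $F(\varphi,S)$ is the set of full registers. The
\emph{deficit} of $\varphi$ is its number of vacant cells. The phase is
\emph{recruiting} if it has a vacant seat. Otherwise it is \emph{filling} if
its deficit is at least $t$, and \emph{ready} if its deficit is less than $t$.

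\begin{definition}\label{def:stack}
The \emph{current} frames and phases of a board $S$ are defined as follows. The
empty frame is current, with rank $m$ and scope $\Reg$. Let $\alpha$ be
current, with rank $g$ and scope $U$. Let $i$ be least such that $S$ has no
record $\close((\alpha,i),\cdot)$. Then $\varphi=(\alpha,i)$ is current, and
$\alpha$ receives a \emph{label}.
\begin{compactitem}
\item If $\varphi$ is recruiting, the label is $\lambda=(i,-1)$. If moreover
$g>0$, then the frame $\alpha\lambda$ is current, with rank $g-1$ and scope
$U$.
\item If $\varphi$ is filling, the label is $\lambda=(i,|F(\varphi,S)|)$. The
frame $\alpha\lambda$ is current, with rank $g$ and scope $F(\varphi,S)$.
\item If $\varphi$ is ready, the label is $(i,\infty)$.
\end{compactitem}
A phase is \emph{over} in $S$ if it was current in an earlier board and is not
current in $S$.
\end{definition}

The current frames form a stack. It is finite, since every step lowers the
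rank or shrinks the scope, and only its last phase can be ready. We order
phases by comparing the sequences $\alpha\,(i,\infty)$ lexicographically. The
following facts are proved in Appendix~\ref{app:order}.

\begin{lemma}[Order Lemma]\label{lem:order}
In every run:
\begin{compactenum}[\upshape(a)]
\item The boards in which a given frame or phase is current form an interval,
throughout which its rank and scope are the same. A current phase can only
move forward in the sequence recruiting, filling, ready.
\item If $\psi$ is over and $\varphi$ is current in the same board, then
$\psi<\varphi$.
\end{compactenum}
\end{lemma}

\head{Zones and views.}
In a record $\close(\varphi,B)$, the component $B$ will be a board in which
$\varphi$ is current and ready. This record \emph{commits} the holders in $B$
of the cells $(R,0)$ with $R\in F(\varphi,B)$. An offer $o$ of layer $0$ can
also be committed by a record $\commit(o)$. Committed offers for the same
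register are ordered first by phase and then by tag.

A \emph{zone} is a triple $Z=(\varphi,\ell,B)$ such that $1\leq\ell\leq c$ and
$\close(\varphi,B)$ has been posted. It stands for a point at which a solo run
can be hidden. For every register $R$ let
\[
\shown(Z,R)=
\begin{cases}
\text{the holder in $B$ of the cell $(R,\ell)$ of $\varphi$}
   &\text{if } R\in F(\varphi,B),\\
\text{the greatest offer for $R$ committed in $B$} &\text{otherwise.}
\end{cases}
\]
If there is no such offer, then $\shown(Z,R)=\bot$, whose value is the initial
value of $R$. The \emph{view} of $Z$ is the memory that maps each $R$ to the
value of $\shown(Z,R)$.

When simulator $p$ \emph{takes} $Z$, it picks, by a fixed rule, a solo run from
$\sigma$ and the view of $Z$ that ends in a decision $\mathit{dec}(v)$. (It
stops if there is none; Lemma~\ref{lem:sound} shows that this does not happen.)
If the solo run writes only to registers of $O$, then $p$ posts $\decide(v)$.
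Otherwise $p$ cuts the solo run after its first write outside $O$ and adds the
result to its table. We say that this option \emph{stems from} $Z$.

\head{The code.}
Whenever a look returns a record $\decide(v)$, the simulator decides one such
value and stops. Otherwise it repeats the following loop. A simulator $p$ is
either \emph{free}, as it is initially, or \emph{engaged} in a phase. An
iteration starts with a look, and all conditions refer to the board $S$ that
this look returns. Then $p$ executes rule~1, followed by rule~2 if it is free
and by rule~3 if it is engaged.

\begin{enumerate}
\item \emph{Help.} Suppose that a current phase $\varphi$ is ready, with
deficit $d$, and let $q$ be the holder of seat $d$. If a register listed in $q$
has a vacant cell, post an offer at the least such cell, with the tag of $q$
and the value listed in $q$. Otherwise post $\close(\varphi,S)$.

\item \emph{Engage.} Starting from the empty frame, find the first current
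phase $\varphi$ that is either recruiting with rank at most $|O|$, or filling
with $O\not\subseteq F(\varphi,S)$. If there is one, choose a new tag and
become engaged in $\varphi$. In the first case post a request at the least
vacant seat. In the second case post an offer at the least vacant cell whose
register is in $O$. This is \emph{the record of the engagement}.

\item \emph{Leave.} Let $p$ be engaged in $\varphi=(\alpha,i)$ with tag $\tau$.
 \begin{compactenum}[(a)]
 \item If $\varphi$ is current and not ready, and the record of the engagement
 is not the holder of its place, become free. We say that $p$ is
 \emph{displaced}.
 \item If $\varphi$ is over, become free and execute the first applicable case,
 if any.
  \begin{compactitem}
  \item There is an offer $o$ with tag $\tau$ at a cell $(R,0)$. Adopt the
  option for $R$ and post $\commit(o)$.
  \item There is an offer with tag $\tau$ at a cell $(R,\ell)$ with
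  $\ell\geq1$, and a record $\close(\varphi,B)$ with $R\in F(\varphi,B)$. Adopt
  the option for $R$.
  \item The record of the engagement is a request and $\alpha$ is current.
  Moreover, the smallest $B$ with $\close(\varphi,B)\in S$ contains this
  request and satisfies $O\subseteq F(\varphi,B)$. Compete for a layer of
  $\varphi$. On obtaining layer $\ell$, take the zone $(\varphi,\ell,B)$.
  \end{compactitem}
 \end{compactenum}
\end{enumerate}
In the first two cases of rule~3(b) we also say that the offer is adopted. The
table of $p$ does not change during an engagement. The search in rule~2 passes
a filling phase only if $O\subseteq F(\varphi,S)$, so $O$ is contained in the
scope of every phase it reaches. Hence the cells mentioned in rules~1 and~2
exist.

\begin{example}
Let $t=2$ and $c=1$. Consider a phase with scope $\{R_1,R_2\}$ in which only
the cell $(R_2,0)$ is vacant. Its deficit is $1$. If the holder of seat $1$
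lists only $R_1$, then the phase is closed and the owner of that request can
compete. If it lists $R_2$, then this option is used to fill the cell. The
deficit drops to $0$, the phase is closed, and the owner of the holder of
seat~$0$ can compete.
\end{example}

\head{Competing.}
Several simulators may compete in the same phase. A competitor $p$ tries the
layers $\ell=1,\ldots,c$ cyclically. In each attempt it posts a new \emph{lock}
on $(\varphi,\ell)$ and looks. A lock is \emph{released} by posting a record
that names it.
\begin{compactitem}
\item If $p$ sees $\won(\varphi)$, or any lock of a greater simulator on a
layer of $\varphi$, released or not, then it releases its lock and gives up.
\item Otherwise, if all locks of other simulators on $(\varphi,\ell)$ are
released, then it posts $\won(\varphi)$ and \emph{obtains} layer $\ell$. It
never releases this lock.
\item Otherwise it releases its lock and makes the next attempt.
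\end{compactitem}
A correct simulator is \emph{stuck} if it competes forever. The next lemma is
proved in Appendix~\ref{app:lock}.

\begin{lemma}[Lock Lemma]\label{lem:lock}
Each layer of a phase is obtained at most once. Moreover, in an infinite run
with at most $f$ crashes and no $\decide$ record:
\begin{compactenum}[\upshape(a)]
\item at most $f/c$ simulators are stuck;
\item if a phase has competitors and all of them are correct, then one of them
obtains a layer.
\end{compactenum}
\end{lemma}

\subsection{Soundness}

\begin{lemma}[Soundness Lemma]\label{lem:sound}
For every finite run there is an execution of $\Pi$, with the same inputs, that
decides every $v$ for which $\decide(v)$ is posted. Moreover, a simulator that
takes a zone always finds a solo run that ends in a decision.
\end{lemma}

The proof has two parts. We first show that no process is made to follow two
alternatives (Lemmas~\ref{lem:unique} and~\ref{lem:adopt}), and then that the
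writes can be ordered consistently with all views (Lemma~\ref{lem:views}).

\begin{lemma}\label{lem:unique}
At most one offer carries a given tag. If $\close(\varphi,B)$ is posted and
$\varphi$ has deficit $d$ in $B$, then no offer carries the tag of the holder
of seat $d$ in $B$.
\end{lemma}
\begin{proof}
Only the tags of requests are copied. A request at seat $d$ of $\varphi$ is
consulted by rule~1 only on boards in which $\varphi$ has deficit $d$. The sets
of occupied cells of $\varphi$ form a chain, so this set is the same in all
those boards. Hence all simulators that consult the request post the same
offer, or all of them close the phase.\qed
\end{proof}

A simulator that posts $\close(\varphi,B)$ may be arbitrarily late. The test in
rule~3(b) makes sure that a zone is only taken if a large enough block was
posted in time.

\begin{lemma}\label{lem:first}
If the zone $(\varphi,\ell,B)$ is taken, then every board in which $\varphi$ is
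over contains a record $\close(\varphi,B^*)$ with
$F(\varphi,B)\subseteq F(\varphi,B^*)$.
\end{lemma}
\begin{proof}
Let $\varphi=(\alpha,i)$, and let $S$ be the board on which the taker applied
rule~3(b). Let $\close(\varphi,B^*)$ be the first close record of $\varphi$ to
be posted. It belongs to $S$, so $B\subseteq B^*$ by the choice of $B$. The
frame $\alpha$ is current in $B$ and in $S$, hence also in between. Therefore
$\varphi$ remains current until $\close(\varphi,B^*)$ is posted.\qed
\end{proof}

Fix a finite run. An offer is \emph{used} if it is adopted or equals
$\shown(Z,R)$ for some register $R$ and some zone $Z$ taken in the run.

\begin{lemma}[Adoption Lemma]\label{lem:adopt}
If an offer is used and the engagement with its tag has ended, then the offer
is adopted.
\end{lemma}
\begin{proof}
Let $o$ be a used offer at cell $(R,\ell)$ of $\varphi$, and suppose that it is
not adopted. Then there is no record $\commit(o)$. So for some record
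$\close(\varphi,B)$, the offer $o$ is the holder of its cell in $B$, and
$R\in F(\varphi,B)$. If $\ell\geq1$, we can choose $B$ so that
$(\varphi,\ell,B)$ is taken. Let $S$ be the board on which the engagement
ended.

Suppose that the owner was displaced. Then $S$ precedes every board in which
$\varphi$ is ready, so the record of the engagement is not a holder in any such
board. But this record is either $o$, a holder in $B$, or the request from
which rule~1 derived $o$, which was also a holder while $\varphi$ was ready.

Hence $\varphi$ is over in $S$, and $o\in B\subseteq S$. If $\ell=0$, the first
case of rule~3(b) applies. If $\ell\geq1$, the second applies by
Lemma~\ref{lem:first}. So $o$ is adopted, a contradiction.\qed
\end{proof}

List the zones $(\varphi,\ell,B)$ taken in the run as $Z_1,\ldots,Z_N$, by
increasing $B$ and, for equal $B$, by increasing $\ell$. This is well defined,
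because $B$ determines $\varphi$ and each layer is obtained at most once. For
an offer $o$ in layer $\ell$ of $\varphi$, put
\[
\kappa(o)=
\begin{cases}
\infty&\text{if }\ell=0,\\
j&\text{if $Z_j$ has phase $\varphi$ and layer $\ell$},\\
0&\text{otherwise.}
\end{cases}
\]
Order the offers for each register by phase, then by $\kappa$, then by tag,
with $\bot$ below all of them. This extends the order on committed offers.

\begin{lemma}[View Lemma]\label{lem:views}
For every register $R$:
\begin{compactenum}[\upshape(a)]
\item If $Z=(\varphi,\ell,B)$ precedes $Z'$ in the list, then
$\shown(Z,R)\leq\shown(Z',R)$. The inequality is strict if $R\in F(\varphi,B)$.
\item If $o$ is an offer for $R$ whose option stems from $Z$, then
$\shown(Z,R)<o$.
\item If a simulator adopts an offer $o$ for $R$ and later takes $Z$, then
$o\leq\shown(Z,R)$.
\end{compactenum}
\end{lemma}
\begin{proof}
Let $Z=(\varphi,\ell,B)$ be any zone in the list. An offer committed in $B$
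belongs to a phase that is over in $B$. By the Order Lemma, that phase is
smaller than $\varphi$. So the phase of $\shown(Z,R)$ is at most $\varphi$, and
\begin{equation}\label{eq:committed}
o\leq\shown(Z,R)\quad\text{for every offer $o$ for $R$ committed in $B$.}
\end{equation}

(a) Let $Z'=(\varphi',\ell',B')$, so that $B\subseteq B'$. If
$R\notin F(\varphi,B)$, then $\shown(Z,R)$ is $\bot$ or is committed in $B'$,
and we apply~\eqref{eq:committed} to $Z'$. Now let $R\in F(\varphi,B)$. If
$\varphi'=\varphi$, then $R$ is still full in $B'$. Both offers belong to
$\varphi$, and the second has the greater $\kappa$. If $\varphi'\neq\varphi$,
then $\varphi$ is over in $B'$, since otherwise two current phases would be
ready in $B'$. By Lemma~\ref{lem:first}, an offer at the cell $(R,0)$ of
$\varphi$ is committed in $B'$. It is greater than $\shown(Z,R)$, and at most
$\shown(Z',R)$ by~\eqref{eq:committed}.

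(b) The engagement with the tag of $o$ started after its owner took $Z$. In the
board on which it started, $\varphi$ was over and the phase of $o$ was current.
So the phase of $o$ is greater than $\varphi$.

(c) The board $B$ contains a request that the simulator posted after the
iteration in which it adopted $o$. So $B$ contains $\commit(o)$, or the close
record that caused the adoption. In both cases some offer $o'\geq o$ for $R$ is
committed in $B$. Apply~\eqref{eq:committed}.\qed
\end{proof}

\begin{proof}[of the Soundness Lemma]
Consider a simulator $p$. Let $o_1,\ldots,o_r$ be the offers it adopts, and
$\sigma_0,\ldots,\sigma_r$ its successive base states. By
Lemmas~\ref{lem:unique} and~\ref{lem:adopt}, $p$ owns at most one further used
offer $o_{r+1}$, which belongs to an engagement that has not ended. The option
of $o_h$ stems from a zone $Y_h$. It consists of a solo run $\rho_h$ from
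$\sigma_{h-1}$ and the view of $Y_h$, followed by the write of $o_h$. If $p$
has posted a decision, then it is not engaged and $o_{r+1}$ does not exist. In
that case let $Y_{r+1}$ and $\rho_{r+1}$ be the zone and the solo run that gave
the decision. Call all these zones, for all $p$, \emph{active}. By rule~3(b),
the solo run $\rho_h$ of an active zone $(\varphi,\ell,B)$ writes only to
$F(\varphi,B)$.

We build a sequence of transitions in stages $j=1,\ldots,N$. In stage $j$ we
first treat every register $R$: we append, in increasing order, the writes of
all used offers $o\leq\shown(Z_j,R)$ for $R$ that have not yet been appended.
Then, if $Z_j$ is active, we append its solo run.

After the writes of stage $j$, the memory is the view of $Z_j$. This is clear
for $j=1$. For $j>1$, if $\shown(Z_j,R)>\shown(Z_{j-1},R)$, then the last write
to $R$ is that of $\shown(Z_j,R)$. Otherwise the two are equal by
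Lemma~\ref{lem:views}(a), and $R$ is not full in the board of $Z_{j-1}$. Then
neither the solo run of stage $j-1$ nor the writes of stage $j$ change $R$.

Next consider the transitions of process $p$. By Lemma~\ref{lem:views}(a)
and~(b), the write of $o_h$ is not appended before $\rho_h$. By~(c), it is
appended before $\rho_{h+1}$, if the latter exists. So the transitions of $p$
occur in the order $\rho_1,o_1,\rho_2,o_2,\ldots$, which is a path of its
transition system. Writes are always enabled, and every solo run starts from
the memory for which it was computed. Hence the sequence is an execution. It
contains all posted decisions.

For the second claim, apply this construction to the run up to the moment at
which $p$ takes a zone $Z$. At that moment $p$ is not engaged and has posted no
decision, so its active zones are $Y_1,\ldots,Y_r$. By
Lemma~\ref{lem:views}(c), after the writes of the stage of $Z$ process $p$ is
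in state $\sigma_r$, and the memory is the view of $Z$. This configuration is
reachable, so solo termination provides the required solo run.\qed
\end{proof}

\subsection{Progress}

Only a bounded number of simulators can be kept waiting on the stack. Let
\[
s=\Bigl\lceil\frac{t}{c+1}\Bigr\rceil
\qquad\text{and}\qquad
P=(m+1)(t-1)+(c+1)\,\frac{m(m+s)}{2s}\enspace .
\]

\begin{lemma}\label{lem:count}
If no current phase of a board is ready, then the current phases have at most
$P$ occupied places in total.
\end{lemma}
\begin{proof}
A recruiting phase has no offers and at most $t-1$ occupied seats. The current
recruiting phases have distinct ranks, so there are at most $m+1$ of them.

A filling phase with scope $U$ has $t$ occupied seats and at least $t$ vacant
cells. So it has at most $(c+1)|U|$ occupied places. At least $s$ of its
registers are not full, so the next scope has size at most $|U|-s$. Hence there
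are $J\leq m/s$ current filling phases, with scopes of sizes at most
$m,m-s,\ldots,m-(J-1)s$. These sizes sum to at most $m(m+s)/(2s)$.\qed
\end{proof}

\begin{lemma}[Progress Lemma]\label{lem:progress}
If $n-f-f/c>P$ and at most $f$ simulators crash, then every correct simulator
decides.
\end{lemma}
\begin{proof}
Correct simulators keep looking, so it suffices to show that a $\decide$ record
is posted. Suppose not. Let $A$ be the set of correct simulators that are not
stuck. By the Lock Lemma, $|A|>P$. By the Soundness Lemma, none of them stops,
so each executes infinitely many iterations.

Call a frame \emph{permanent} if it is current from some moment on. The empty
frame is permanent and the stack has bounded depth. Let $\alpha$ be the longest
permanent frame, and let $g$ be its rank. The labels of the proper prefixes of
$\alpha$ are eventually constant. So each of these frames has a phase that is
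current forever and never ready. Call these the \emph{outer} phases. Choose a
time $T$ after which $\alpha$ is current, the sets of occupied places of the
outer phases do not change, and only correct simulators take steps.

A free simulator that looks after $T$ does not engage in an outer phase, since
it would then occupy a vacant place. We deduce:
\begin{equation}\label{eq:rank}
\text{a simulator that is free at a look after $T$ has $|O|\leq g$.}
\end{equation}
This is trivial if $g=m$. If $g<m$, then some outer phase is recruiting with
rank $g+1$, and a simulator with $|O|>g$ would engage in it or in an earlier
one.

\head{Case 1: the round of $\alpha$ grows forever.}
Take a phase $\varphi$ of $\alpha$ that becomes current after $T$. All
simulators that engage in it are correct. Let $B_0$ be the smallest board for
which $\close(\varphi,B_0)$ is ever posted, and let $d$ be the deficit of
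$\varphi$ in $B_0$. Let $p$ own the holder of seat $d$ in $B_0$. By rule~1, the
set $O$ of $p$ is contained in $F(\varphi,B_0)$. The boards in which $\varphi$
is not ready precede $B_0$, so $p$ is not displaced. By Lemma~\ref{lem:unique},
no offer carries its tag. Eventually $p$ sees that $\varphi$ is over, while
$\alpha$ is current. Every close record of $\varphi$ that it sees has a board
$B\supseteq B_0$. So $p$ competes.

By the Lock Lemma, some competitor takes a zone. It has requested a seat of
rank $g$, so it has at least $g$ options. As it posts no decision, it gains
another. It is free at its next look, contradicting~\eqref{eq:rank}.

\head{Case 2: some phase $\varphi$ of $\alpha$ is current forever.}
Then the label of $\alpha$ is eventually constant. No longer frame is
permanent, so from some moment on $\varphi$ is ready, or is recruiting with
$g=0$. It cannot be ready forever, because each iteration of a simulator in $A$
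closes it or leaves it with a smaller deficit than that simulator saw.

So $\varphi$ is recruiting forever and $g=0$. Every free simulator that looks
late enough posts a request at a seat of $\varphi$ that it sees vacant. It can
do so at most $t$ times. Hence every simulator of $A$ ends up in an engagement
that never ends. The phase of this engagement is $\varphi$ or an outer phase,
so it is not ready. The simulator is never displaced, so its record is the
holder of its place forever. Thus $|A|$ distinct places of current phases are
occupied, contradicting Lemma~\ref{lem:count}.\qed
\end{proof}

\section{Space complexity of set agreement}
\label{sec:complexity}

We now choose the parameters. The table compares the resulting lower bounds
with that of~\cite{EGZ18}. The upper bound is $n-k+1$ in every row.

\begin{center}
\begin{tabular}{|l|l|l|}
\hline
 & bound of~\cite{EGZ18} & new bound\\
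\hline
$k=\sqrt n$ & $\sqrt n$ & $\Omega(n^{2/3})$\\
$k=n/2$ & $2$ & $\Omega(n^{2/3})$\\
$k=n-d$, where $1\leq d\leq n/2$ & $2$ & more than $\sqrt d-\frac12$\\
\hline
\end{tabular}
\end{center}

A larger $t$ makes recruiting phases more expensive, but makes scopes shrink
faster. The two costs balance when $s$ is about $\sqrt m$.

\begin{theorem}\label{thm:simulation}
Let $\Pi$ be a solo-terminating protocol for $n$ processes with $m$ registers.
If $n-f>3(c+1)\,m^{3/2}+f/c$ for some integer $c\geq1$, then $\Pi$ has an
$f$-resilient simulation.
\end{theorem}
\begin{proof}
Take $t=(c+1)(\lceil\sqrt m\,\rceil-1)+1$. Then $s=\lceil\sqrt m\,\rceil$ and
\[
\frac{P}{c+1}=(m+1)(s-1)+\frac{m^2}{2s}+\frac m2
\leq 2m^{3/2}+\frac{m^{3/2}}{2}+\frac m2\leq 3m^{3/2}\enspace .
\]
Apply the Soundness and Progress Lemmas.\qed
\end{proof}

\begin{theorem}\label{thm:main}
Let $n>k\geq1$. Every solo-terminating protocol that solves $k$-set agreement
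for $n$ processes uses at least $\bigl((n-k)^2/(12n)\bigr)^{2/3}$ registers.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:impossible}, the protocol has no $k$-resilient simulation.
So Theorem~\ref{thm:simulation} gives $n-k\leq3(c+1)m^{3/2}+k/c$ for every
integer $c\geq1$. Take $c=\lceil 2k/(n-k)\rceil$. Then $k/c\leq(n-k)/2$ and
$c+1\leq2n/(n-k)$. Hence $(n-k)^2\leq12\,n\,m^{3/2}$.\qed
\end{proof}

\subsection{The case of few survivors}

Theorem~\ref{thm:main} says nothing when $n-k=O(\sqrt n)$. The reason is the
term $f/c$, which accounts for stuck simulators. With a single seat we can
remove it, by letting the simulators take turns instead of competing.

\begin{theorem}\label{thm:turns}
Let $\Pi$ be a solo-terminating protocol for $n$ processes with $m$ registers.
If $n-f>m(m+1)$, then $\Pi$ has an $f$-resilient simulation. Consequently, if
$\Pi$ solves $k$-set agreement and $n>k\geq1$, then $m(m+1)\geq n-k$.
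\end{theorem}
\begin{proof}
Take $t=c=1$, so that $P=m(m+1)$. A ready phase now has deficit $0$, so rule~1
always closes it and never posts an offer. Divide the phases of each frame into
\emph{epochs} of $n$ consecutive rounds, and make three changes.
\begin{compactitem}
\item The $n$ phases of an epoch share their seat. Only the first of them can
be recruiting, since the seat is occupied by the time it is closed.
\item If $p$ posts a request, then the phase $\varphi$ of its engagement is the
$p$-th phase of the epoch. It is displaced if its request is not the holder
while one of the first $p$ phases of the epoch is current and not ready. It
applies rule~3(b) when none of these $p$ phases is current.
\item A simulator that competes obtains layer $1$ at once.
\end{compactitem}

Only $p$ can compete in the $p$-th phase of an epoch, and it requests that seat
at most once. So each layer is obtained at most once, and no simulator is
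stuck. The Order Lemma and Lemma~\ref{lem:count} hold with the same proofs.
Every offer is the record of an engagement at a cell, and the rules for these
engagements are unchanged. The conditions in the last case of rule~3(b) are
also unchanged. Hence Lemmas~\ref{lem:sound}--\ref{lem:views} hold with the
same proofs.

In the proof of the Progress Lemma, $A$ now consists of all correct simulators,
so $|A|\geq n-f>P$. Statement~\eqref{eq:rank} is proved as before. So is
Case~2: if the engagement of a request never ends, then a phase of its epoch is
current forever and not ready, and the request is the holder of its seat.

In Case~1, take an epoch of $\alpha$ that starts after $T$. Let $B_j$ be the
smallest board in a close record of its $j$-th phase. Let $h(j)$ be the owner
of the holder of the seat in $B_j$. Since $B_1\subseteq\cdots\subseteq B_n$,
the map $h$ from $\{1,\ldots,n\}$ to itself is nondecreasing. So it has a fixed
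point $p$. Every board on which $p$ could be displaced precedes $B_p$, in which
its request is the holder. Hence $p$ is not displaced, and eventually applies
rule~3(b) while $\alpha$ is current. The board $B\supseteq B_p$ that it selects
contains its request, and the whole scope is full in $B$. So $p$ takes a zone,
which contradicts~\eqref{eq:rank} as before.

The last claim of the theorem follows from Theorem~\ref{thm:impossible}.\qed
\end{proof}

Together with the upper bound of~\cite{BRS18}, this shows that $k(n)$-set
agreement can be solved with a bounded number of registers if and only if
$n-k(n)$ is bounded. For parameterized systems we obtain the following.

\begin{corollary}
Consider a solo-terminating protocol for $n$ processes with $m$ registers and
inputs from $\{0,\ldots,n-1\}$, in which every decided value is an input. Then
some execution decides at least $n-m(m+1)$ distinct values.
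\end{corollary}
\begin{proof}
Let $k=n-m(m+1)-1$. If $k\leq0$, one decision is enough, and solo termination
provides it. If $k\geq1$ and no execution decides more than $k$ values, then
the protocol solves $k$-set agreement, contradicting
Theorem~\ref{thm:turns}.\qed
\end{proof}

The corollary applies in particular to a leader and arbitrarily many identical
contributors that share a fixed number of registers. The bound
of~\cite{EGZ18} guarantees about $n/m$ distinct values in this situation.

Finally, the simulations of Theorems~\ref{thm:simulation} and~\ref{thm:turns}
do not depend on what $\Pi$ computes. They apply to every colorless task, that
is, every task in which a process may copy the decision of another. If such a
task has no deterministic solution for $n$ processes that tolerates $f$
crashes, then its solo-terminating solutions obey both of our bounds with $f$
in place of $k$.

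\appendix

\section{The order of phases}\label{app:order}

\begin{proof}[of Lemma~\ref{lem:order}]
(a) We use induction on the length of the frame, and show in addition that its
label never decreases while it is current. The empty frame is always current,
with rank $m$ and scope $\Reg$. Suppose that $\alpha$ is current during an
interval, with constant rank and scope. Its round never decreases, so each of
its phases is current during an interval. Within a phase, occupied places stay
occupied. So the phase only moves forward in the sequence recruiting, filling,
ready, and its set of full registers only grows. Hence the label of $\alpha$
never decreases, and each frame $\alpha\lambda$ is current during an interval.
The rank of $\alpha\lambda$ is determined by $\alpha$ and $\lambda$. Its scope
is either that of $\alpha$, or a growing set whose size is fixed by $\lambda$.
In both cases it is constant.

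(b) Let $\psi$ be over and $\varphi$ current in $S$, and let $S'\subseteq S$ be
a board in which $\psi$ is current. Let $\beta$ be the longest common prefix of
the frames of $\psi$ and $\varphi$. It is current in both boards. Let $x$ and
$y$ be the pairs that follow $\beta$ in the sequences by which $\psi$ and
$\varphi$ are compared. Then $y$ is at least the label of $\beta$ in $S$. We
show that $x<y$.

If $\psi$ is a phase of $\beta$, then its round is smaller than the round of
$\beta$ in $S$, because $\psi$ is over. So $x<y$. Otherwise $x$ is the label of
$\beta$ in $S'$, which gives $x\leq y$, and the second component of $x$ is
finite. If $\varphi$ is a phase of $\beta$, then the second component of $y$ is
$\infty$, so $x\neq y$. If it is not, then $x\neq y$ by the choice of
$\beta$.\qed
\end{proof}

\section{Locks}\label{app:lock}

\begin{proof}[of Lemma~\ref{lem:lock}]
A simulator competes in a phase only after the phase is over, and cannot engage
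in it again. So it competes in each phase at most once. Suppose that two
simulators obtain the same layer of $\varphi$. Each posts its last lock before
its last look in the competition, and never releases it. The one that looks
later sees the lock of the other, a contradiction.

(a) Let $p$ be stuck in $\varphi$. Then $\won(\varphi)$ is never posted, and no
greater simulator ever posts a lock on a layer of $\varphi$. Every other
correct competitor is therefore smaller than $p$, and gives up at the latest
when it sees a lock of $p$. In particular $p$ is the only simulator stuck in
$\varphi$. From some moment on, the unreleased locks of other simulators on
layers of $\varphi$ no longer change. They belong to simulators that crashed
while competing in $\varphi$, and each of these has at most one. The attempts
of $p$ keep failing on all $c$ layers, so there are at least $c$ such
simulators. A simulator crashes during at most one competition. Hence at most
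$f/c$ simulators are stuck.

(b) By the argument for (a), the greatest competitor is not stuck. So it
obtains a layer or gives up. It gives up only on seeing $\won(\varphi)$, and
the simulator that posted this record obtained a layer.\qed
\end{proof}

\end{document}
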